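# The transfer index theorem for analytic torsion forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lott conjectured that his secondary analytic index, defined by Bismut–Lott torsion forms, is the Becker–Gottlieb transfer. Bunke and Gepner extended this to the transfer index conjecture in differential algebraic K-theory. We settle both conjectures. For every smooth bundle with closed fibres and every local system, we compute the difference of the two indices. It is an explicit characteristic class involving the numbers $\zeta'(-2k)$. It vanishes for odd-dimensional fibres and is always killed by 4. It has order exactly 4 for an $\mathbb{RP}^8$-bundle over $S^8$, so both conjectures are false without the correction.

## 1. Introduction

As in [Lo], let $R$ be a right-regular, right-Noetherian ring. Fix a homomorphism $\rho:R\to\operatorname{End}(\mathbb C^m)$ making $\mathbb C^m$ flat over $R$. A *local system* $F$ is a locally constant sheaf of finitely generated $R$-modules. A Hermitian metric $h$ on the flat bundle $F_{\mathbb C}=F\otimes_\rho\mathbb C^m$ gives the closed odd form

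$$c(F,h)=\sum_{j\ge0}\frac{(2\pi i)^{-j}}{j!}\operatorname{Tr}\big(\tfrac12h^{-1}\nabla h\big)^{2j+1}.$$

These forms define the Borel regulator, a map of spectra $KR\to\mathbf H=\prod_{j\ge0}\Sigma^{2j+1}H\mathbb R$. Let $\mathcal F_R$ be its fibre. The differential K-group $\widehat{KR}(M)$, recalled in §3, comes with maps

$$\Omega^{\rm ev}(M)/\operatorname{im}d\xrightarrow{\ a\ }\widehat{KR}(M)\xrightarrow{\ \operatorname{curv}\ }\Omega^{\rm odd}(M)$$

whose composite is $d$. The kernel of $a$ is the regulator image of $KR^{-1}(M)$. The kernel of $\operatorname{curv}$, the group of *flat classes*, is $\mathcal F_R^0(M)$. A pair $(F,h)$ has a class $\operatorname{cycl}(F,h)$ with curvature $c(F,h)$.

Let $M\to B$ be a smooth bundle with closed fibre $Z$. Give it a *geometry*, meaning a vertical metric and a horizontal distribution. Let $H^i=H^i(Z;F)$ be the fibrewise cohomology and $\mathcal T$ the Bismut–Lott torsion form [BL]. The analytic index is

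$$\operatorname{ind}(F,h)=\sum_i(-1)^i\operatorname{cycl}(H^i,h_{L^2})+a(\mathcal T)\in\widehat{KR}(B).$$

The Becker–Gottlieb transfer $\operatorname{tr}$ has a differential refinement $\widehat{\operatorname{tr}}$. The *transfer index conjecture* of Bunke and Gepner [BG], stated for number rings, says that $\operatorname{ind}=\widehat{\operatorname{tr}}\circ\operatorname{cycl}$.

Lott's earlier conjecture [Lo, Conjecture 1] concerns his groups $\overline K{}^0_R$, built from triples $(F,h,\alpha)$. It asks for a natural map $\overline K{}^0_R\to\mathcal F^0_R$, compatible with the exact sequences of the two theories, that takes his pushforward $\pi_!$ to $\operatorname{tr}$.

For a real vector bundle $V$ put

$$J(V)=\frac12\sum_{k\ge1}\frac{(4k+1)!}{2^{4k}\,((2k)!)^2}\,\zeta'(-2k)\operatorname{ch}_{2k}(V\otimes\mathbb C),\qquad \operatorname{ch}_{2k}\in H^{4k}.$$

This is the class of Bismut and Goette [BGo], in the normalization of [BL].

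**Theorem A.** *Let $B$ be a manifold homotopy equivalent to a finite complex. For every bundle $M\to B$ with closed fibres and every $(F,h)$,*

$$\operatorname{ind}(F,h)=\widehat{\operatorname{tr}}\big(\operatorname{cycl}(F,h)\big)+a\Big(\int_Z\operatorname{rk}(F_{\mathbb C})\,e(TZ)\,J(TZ)\Big).$$

*The formula $\kappa(F,h,\alpha)=\operatorname{cycl}(F,h)-a(\alpha)$ defines a natural map $\overline K{}^0_R\to\mathcal F^0_R$, and $\kappa\pi_!-\operatorname{tr}\kappa$ is the same correction term.*

**Theorem B.** *(i) The correction term is killed by 4. Hence both conjectured equalities hold after multiplication by 4. They hold exactly if $\dim Z$ is odd, or if the virtual rank is divisible by 4.*

*(ii) Let $R=F=\mathbb Z$, and let $W\to S^8$ be the octonionic Hopf bundle. The correction has order 2 for the sphere bundle of $W\oplus\mathbb R$ and order 4 for its real projective bundle. The transfer index conjecture is therefore false. Lott's conjecture is false for every choice of the natural map.*

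The proofs apply componentwise to a finite family of representations $\rho$. They also commute with linear maps on the coefficients of $\mathbf H$. Taking all embeddings of a number ring and projecting to $K_*(R)\otimes\mathbb R$ gives the setting of [BG]. There $B$ may be any manifold, because the flat groups of finite complexes are compact and so there is no $\lim^1$ term.

The main step is a topological uniqueness theorem. From now on, bases are manifolds homotopy equivalent to finite complexes. Fibres are compact and may have boundary, and corners are rounded.

**Theorem C.** *Let $\mathcal X$ be a space and $E$ a spectrum. Suppose that each smooth bundle $Y\to B$ with a map $Y\to\mathcal X$ is assigned a class $\delta(Y)\in E^0(B)$, naturally under pullback, with the following properties.*

- **(S)** *$\delta(Y\times I)=\delta(Y)$.*
- **(G)** *If $Y=Y_1\cup_{Y_0}Y_2$ is cut along a subbundle $Y_0$ of neatly embedded hypersurfaces, possibly empty, then $\delta(Y)=\delta(Y_1)+\delta(Y_2)-\delta(Y_0)$.*
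- **(N)** *$\delta(Y)=0$ if $Y$ is a linear disc bundle over a finite cover of $B$.*

*Then $\delta=0$.*

Theorem A also has a consequence that does not mention differential K-theory.

**Corollary D.** *Let $Z$ be closed and odd-dimensional. Let $F$ be a fibrewise acyclic local system over a subfield $k\subset\mathbb C$, not necessarily unitary. Then the periods of $\mathcal T$ in degree $2j$ lie in the rational span of the Borel regulators of $K_{2j+1}(k)$.*

**Previous results.** The two indices have the same curvature by Bismut–Lott [BL], and the same image in $KR^0(B)$ by Dwyer–Weiss–Williams [DWW]. When $B$ is a point, their equality comes from the Cheeger–Müller and Bismut–Zhang theorems [Lo, BZ]. Bunke and Gepner verified several consequences of their conjecture.

Analytic and topological higher torsion have been compared in three settings:

- for bundles with a fibrewise Morse function [BGo, Go];
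- for trivial coefficients, using Igusa's axioms for unipotent bundles [PZZ2, Ig];
- for unitary coefficients, assuming fibrewise Thom–Smale transversality [PY].

Theorem A needs none of these hypotheses. Theorem C follows Igusa's axiomatic strategy, which Ohrt [Oh] extended to finite holonomy, but it is integral and allows arbitrary monodromy and coefficients. Theorem A determines $\mathcal T$ modulo $\ker a$. We do not claim the finer comparison with Igusa–Klein torsion as a real class.

The two main recent inputs are the theorem of Lobo Fernandes [LF] and the gluing formula of Puchol–Zhang–Zhu [PZZ1]. We cite their arXiv versions and state them in §2 and §5. We do not use [DWW].

## 2. Proof of Theorem C

### 2.1 Stable moduli of handlebodies

Write $Q=\Omega^\infty\Sigma^\infty$. A map is *acyclic* if its homotopy fibres have the integral homology of a point. Acyclic maps are preserved by homotopy pullback and induce equivalences of suspension spectra.

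Let $n\ge3$. Let $L$ be a connected based space homotopy equivalent to a finite complex. Let $\theta$ be a vector bundle of rank $2n+1$ on $L$, trivialized at the base point. Let $\mathcal M(L,\theta)$ classify compact $(2n+1)$-manifolds $N$ equipped with

- an embedded disc $D^{2n}\subset\partial N$, and
- a bundle map $TN\to\theta$ that is standard on this disc,

such that $N\to L$ and $\partial N\to N$ are $n$-connected. Let $\mathcal M_\infty(L,\theta)$ be the telescope of boundary connected sum with the framed manifold $S^n\times D^{n+1}$.

**Theorem 2.1** (Lobo Fernandes [LF, Theorem B], extending [BP]). *The map*

$$\mathcal M_\infty(L,\theta)\to Q(L_+),$$

*given on each stage by the transfer translated by a multiple of the base point, is acyclic.*

To obtain this from the statement in [LF], take the tangential structure $\Theta=(L,S(\theta))$ and the object $D^{2n}$. Since $S(\theta)\to L$ is $2n$-connected, the condition "strongly $n$-connected" is equivalent to our two connectivity conditions. The moduli space is nonempty, as it contains a thickening of the $n$-skeleton of $L$.

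By Genauer's theorem [Ge], the target in [LF] is the infinite loop space of

$$\operatorname{cofib}\big(S(\theta)^{-\theta}\to L^{-\theta}\big)\simeq\Sigma^\infty L_+.$$

The map is the Pontryagin–Thom construction using the normal vector along $\partial N$, which is the Becker–Gottlieb transfer. It is natural in $(L,\theta)$.

**Lemma 2.2.** *Let $B$ be equivalent to a finite complex of dimension at most $d$, and let $B^\sharp\to B$ be acyclic. There is a base $B'$, also equivalent to a finite complex of dimension at most $d$, and a map $B'\to B^\sharp$ such that $E^0(B)\to E^0(B')$ is injective.*

*Proof.* The inverse equivalence $\Sigma^\infty B_+\to\Sigma^\infty B^\sharp_+$ factors through a finite subcomplex of the $d$-skeleton of $B^\sharp$. Thicken that subcomplex to a manifold. ∎

### 2.2 Constructions

Fix the bundle $Y\to B$ on which we want $\delta$ to vanish. We may assume that its total space is connected. Let $X$ be a finite complex equivalent to that total space, with the induced map to $\mathcal X$. Let $\xi\to X$ correspond to the vertical tangent bundle. Fix $d$ as in Lemma 2.2. All bases in the induction will satisfy this dimension bound.

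A *$\xi$-bundle* is a bundle $Y$ with a map $u:Y\to X$ and a stable isomorphism of its vertical tangent bundle with $u^*\xi$. Its transfer gives a map $t(Y):B\to Q(X_+)$, and $t$ satisfies (S) and (G) [Do]. Call $Y$ *null* if $t(Y)$ is homotopic to a locally constant map.

Choose a compact $\xi$-manifold $X_0$ for which $X_0\to X$ is an equivalence. For example, take the disc bundle of $\xi$ over a Euclidean regular neighbourhood of $X$.

Induction over handles shows that $\delta$ vanishes on bundles pulled back from a point. Also, (S) and (G) give $\delta(Y\times S^r)=(1+(-1)^r)\delta(Y)$.

**Pushouts.** After multiplying source and target by discs, any fibre-preserving map of $\xi$-bundles over $X$ can be represented by a codimension-zero embedding. Indeed, embed the source fibrewise in a large disc and take the graph of the map. The $\xi$-structures stably trivialize the normal bundle, and they trivialize it once its rank is large. In the same way we can embed into the boundary of the target.

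Gluing along such embeddings realizes the fibrewise homotopy pushout of any diagram $Y_1\leftarrow Y_0\to Y_2$ over $X$ by a $\xi$-bundle. Its invariant is

$$\delta(Y_1)+\delta(Y_2)-\delta(Y_0).\tag{2.1}$$

The same formula holds for $t$.

**Suspension.** Say that $Y$ has *type $(j,l)$* if each $Y_b\to X$ is $j$-connected and $H^i(Y_b;\mathcal L)=0$ for all $i>l$ and all local coefficients $\mathcal L$.

After multiplying by discs, embed $Y\subset B\times\operatorname{int}X_0$ with both fibres of dimension $m$. As in Waldhausen's stabilization [Wa], put

$$\Sigma_rY=(Y\times D^r)\cup_{Y\times S^{r-1}}(B\times X_0\times S^{r-1}\times I).$$

This $\xi$-bundle has fibre dimension $m+r$ and satisfies $\delta(\Sigma_rY)=(-1)^r\delta(Y)$. It is null if $Y$ is null.

The pair $(X,\Sigma_rY_b)$ is equivalent to $(X,Y_b)\times(D^r,S^{r-1})$. So if $Y$ has type $(j,l)$ with $l\ge\dim X$, and $r\ge2$, then $\Sigma_rY$ has type $(j+r,l+r)$.

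Fix $j_0>\max(3,d,\dim X,\operatorname{rk}\xi)$. For $n\ge j_0$, let $\theta_n$ be the stabilization of $\xi$ to rank $2n+1$.

### 2.3 The induction

**Lemma 2.3.** *If $Y$ is null of type $(j,j)$ with $j\ge j_0$, then $\delta(Y)=0$.*

*Proof.* Take $m\ge2j$ in the suspension construction, and put

$$r=m+2-2j,\qquad n=j+r,\qquad N=\Sigma_rY\times D^3.$$

Then $N$ is null, has type $(n,n)$ and has fibre dimension $2n+1$. Moreover $\delta(N)=\pm\delta(Y)$.

The factor $D^3$ makes $(N_b,\partial N_b)$ 2-connected. By Poincaré duality, its homology with any local coefficients vanishes in degrees at most $n$. So the pair is $n$-connected.

The total space of $N$ has cohomological dimension at most $d+n\le 2n$. Its $\xi$-structure therefore comes from a bundle map to $\theta_n$. The map of frame bundles $\operatorname{Fr}(\partial N_b)\to\operatorname{Fr}(\theta_n)$ is $n$-connected, and $n>d$. So we can choose a family of boundary discs and homotope the structure to be standard on them. Thus $N$ is classified by a map $B\to\mathcal M(X,\theta_n)$.

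Since $N$ is null, the map $B\to\mathcal M_\infty(X,\theta_n)$ lifts, on each component, to a homotopy fibre of the map in Theorem 2.1. That fibre is acyclic, so the lift is stably homotopic to a constant map. By compactness, this already holds in some finite complex $B'$ mapping to the fibre.

The complex $B'$ maps into a finite stage of the telescope. So, after thickening, it carries a bundle whose pullback to $B$ is $N$ with finitely many constant copies of $S^n\times D^{n+1}$ attached. These copies do not change $\delta$. Hence $\delta(N)$ is pulled back from a point, and it vanishes. ∎

**Lemma 2.4.** *If $Y$ is null of type $(j,l)$ with $l\ge j\ge j_0$, then $\delta(Y)=0$.*

*Proof.* We induct on $l-j$, starting from Lemma 2.3. Suppose $l>j$. Since $j>d$, there is a section of $Y\to B$ along which $u$ is constant, after a homotopy of $u$.

Apply Theorem 2.1 with $n=j$ to each based pair $(Y_b,u^*\theta_j)$. By naturality we obtain an acyclic map of bundles over $B$,

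$$\mathcal M_\infty(Y_b,u^*\theta_j)\longrightarrow Q(Y_{b+}).$$

Pull it back along the zero section and apply Lemma 2.2. After a base change that is injective on $E^0$, we obtain a null $\xi$-bundle $N$ with a fibrewise $j$-connected map $N\to Y$.

The fibres of $N$ have dimension $2j+1$ and are $j$-connected relative to their boundaries. By duality $N$ has type $(j,j)$, so $\delta(N)=0$.

Let $Y'$ realize the pushout of $Y\leftarrow N\to B\times X_0$. It is null, and $\delta(Y')=\delta(Y)$ by (2.1). The map $X_0\to Y'_b$ is $j$-connected, so its retraction $Y'_b\to X$ is $(j+1)$-connected. By Mayer–Vietoris, $Y'_b$ has no cohomology above degree $\max(l,j+1)=l$. So $Y'$ has type $(j+1,l)$, and the induction hypothesis applies. ∎

Now return to the original bundle $Y$. The Barratt–Priddy–Quillen–Segal map

$$\operatorname{hocolim}_k(X^k)_{h\Sigma_k}\to Q_0(X_+)$$

is given by transfers of finite covers, and it is acyclic [RW]. Apply Lemma 2.2 to its pullback along $\chi(Y_b)-t(Y)$. We may then assume that there is a finite cover $\widetilde B\to B$, with a map $\tilde u:\widetilde B\to X$, whose transfer is $-t(Y)$ up to a constant.

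The bundle $Y\sqcup D(\tilde u^*\xi)$ is null. By (G) and (N) it has the same invariant as $Y$. Its $j_0$-fold suspension satisfies the hypotheses of Lemma 2.4. This proves Theorem C. ∎

## 3. The cycle map

We recall the construction of [BG, §3] and [BNV]. The group $\widehat{KR}(M)$ is $\pi_0$ of the homotopy pullback

$$\widehat{\mathcal K}(M)=\operatorname{Map}(M,\Omega^\infty KR)\times_{\operatorname{Map}(M,\Omega^\infty\mathbf H)}\Omega^{\rm odd}_{\rm cl}(M).$$

Every $y\in\widehat{KR}(\mathbb R\times M)$ satisfies the homotopy formula

$$y|_1-y|_0=a\Big(\int_0^1\operatorname{curv}y\Big).\tag{3.1}$$

The form $c$ is additive under orthogonal sums. It is therefore a map of sheaves of $E_\infty$-spaces, from metrized flat bundles to closed forms.

Evaluate these sheaves on simplices and take realizations. Since metrics form a convex set, we get an $E_\infty$-map from the groupoid of complex vector spaces to $\Omega^\infty\mathbf H$. Its group completion is the regulator on $K\mathbb C$.

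The spectrum $KR$ is the K-theory of finitely generated modules, and complexification is exact. We thus obtain the regulator on $KR$, together with a map $\operatorname{cycl}$ of sheaves of $E_\infty$-spaces from metrized local systems to $\widehat{\mathcal K}$.

**Lemma 3.1.** *Consider flat complex bundles with a flat filtration, or exact complexes of flat bundles, with metrics on the terms and their subquotients. Suppose that a closed form naturally attached to such data is exact whenever the data split flatly and orthogonally. Then it is always exact.*

*Proof.* By homotopy, its class is independent of the metrics. So it is a real cohomology class of the discrete structure group $G=G_0\ltimes U$, where $G_0$ preserves a splitting and $U$ is unipotent. The class vanishes on $G_0$.

Some central element $z\in G_0$ acts by positive powers of 2 on the quotients of a central filtration of $U$. So $z-1$ is invertible on $H_q(U;\mathbb Q)$ for $q>0$. Being central, $z$ acts trivially on $H_*(G_0;H_q(U;\mathbb Q))$. These groups therefore vanish for $q>0$, and $G_0\to G$ is a rational homology equivalence. ∎

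A short exact sequence $0\to F'\to F\to F''\to0$ with metrics has a torsion form $T$ [BL]. It satisfies $dT=c(F)-c(F')-c(F'')$ and vanishes for orthogonal direct sums.

**Lemma 3.2.** $\operatorname{cycl}(F)-\operatorname{cycl}(F')-\operatorname{cycl}(F'')=a(T)$.

For number rings this is due to Bunke and Tamme [BT].

*Proof.* The sequence gives a path from $[F]$ to $[F']+[F'']$ in $\operatorname{Map}(M,\Omega^\infty KR)$. The regulator takes it to a path between the two curvature forms. Up to homotopy, such a path is a form $T'$ modulo exact forms with $dT'=dT$. The left side of the lemma equals $a(T')$.

The form $T'$ is natural and depends only on the complexified sequence. It vanishes for orthogonal direct sums, because $\operatorname{cycl}$ is an $E_\infty$-map. Apply Lemma 3.1 to $T-T'$. ∎

This is the defining relation of Lott's groups, so $\kappa$ is well defined.

The next lemma will let us divide by 2 without losing torsion information. For connected $B$, consider the real vector space

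$$\overline\Omega(B)=\Omega^{\rm ev}(B)/(\operatorname{im}d+\mathbb R).$$

Choose a metrized representative $(S,h_S)$ of each isomorphism class of simple flat complex bundles on $B$. Use the constant metric on the trivial line bundle.

**Lemma 3.3.** *There is a unique function $\lambda$ from metrized flat complex bundles to $\overline\Omega(B)$ such that $\lambda(S,h_S)=0$ and $\lambda(F)-\lambda(F')-\lambda(F'')=T$ for every short exact sequence.*

*Proof.* For $F_1\subseteq F_2\subseteq F$, Lemma 3.1 gives, modulo exact forms,

$$T(F_1\subseteq F_2)+T(F_2\subseteq F)=T(F_1\subseteq F)+T(F_2/F_1\subseteq F/F_1).\tag{3.2}$$

The cases with equal terms describe changes of metric.

We induct on length. If $F$ is simple, let $\lambda(F)$ be the torsion form of an isomorphism $S\to F$. Two such isomorphisms differ by a scalar. Rescaling a metric by a constant changes this form by a constant, because $\operatorname{Tr}(h^{-1}\nabla h)^{2j}=0$ for $j>0$.

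Otherwise choose $0\ne F_1\subsetneq F$ and put $\lambda(F)=\lambda(F_1)+\lambda(F/F_1)+T$. By (3.2), this is independent of the auxiliary metrics and has the required dependence on the metric of $F$. Again by (3.2), nested subbundles give the same value.

Any two choices $F_1,F_2$ can be compared through their intersection or their sum, unless $F=F_1\oplus F_2$. In that case the two values agree for an orthogonal sum metric, and hence for every metric. ∎

By Lemmas 3.2 and 3.3, the element

$$\mu(F)=\operatorname{cycl}(F,h)-a\big(\lambda(F_{\mathbb C},h)\big)\in\widehat{KR}(B)/a(\mathbb R)$$

is independent of $h$ and additive on exact sequences.

## 4. The differential transfer

We use the Pontryagin–Thom construction of [BG, §4], adding a vector field in the manner of Dold [Do].

Let $u_n$ be the $O(n)$-equivariant Mathai–Quillen Thom form on $\mathbb R^n$, compressed radially into the ball of radius $1/2$. It is twisted by the orientation character.

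Let $O\to B$ be a submersion with a geometry and with vertical tangent bundle $T$. The Bismut connection and $u_n$ give a Thom form $U$ on $T$. Let $v$ be a vertical vector field such that $\{|v|\le1\}$ is proper over $B$.

Embed $O$ fibrewise in $B\times\mathbb R^k$. Identify its normal bundle $\nu$ with a tubular neighbourhood, and choose a Thom form $U_\nu$.

A class $x\in\widehat{KR}(O)$ has a unique suspension $\tilde x$ on $T\oplus\nu=O\times\mathbb R^k$ with curvature $\operatorname{curv}(x)\wedge U\wedge U_\nu$. Here a suspension is a differential class of degree $k$, supported in $D(T)\times_O D(\nu)$, whose fibre integral is $x$. It exists and is unique because fibre integration is an equivalence on the two topological corners of the defining pullback.

Define $\Phi:\nu\to T\oplus\nu$ by $\Phi(p,y)=(v(p),y)$. Extend $\Phi^*\tilde x$ by zero and put

$$\hat t_v(x)=\int_{\mathbb R^k}\Phi^*\tilde x.$$

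The following properties are immediate from the construction.

1. It is natural in $B$, and its curvature is $\int_{O/B}\operatorname{curv}(x)\wedge v^*U$. By (3.1) it is independent of the embedding and of $U_\nu$.
2. It sends $a(\alpha)$ to $a(\int\alpha\wedge v^*U)$. On flat classes it is Dold's transfer.
3. It depends only on a neighbourhood of $\{|v|\le1\}$, and it is additive over disjoint pieces.

For a compact bundle $Y$, we always take the geometry and $(F,h)$ to be products near $\partial Y$. Take $O=\operatorname{int}Y$. In the collar take $v=\beta(s)\partial_s$, where $s$ is the outward coordinate and $\beta$ increases from 0 to a value above 1. Elsewhere take $v=0$. This defines $\widehat{\operatorname{tr}}$. For closed fibres it is the differential Becker–Gottlieb transfer.

Since $\int_0^\infty u_1=\frac12$, the class $x=\operatorname{cycl}(F,h)$ satisfies

$$\operatorname{curv}\widehat{\operatorname{tr}}(x)=\int_{Y/B}e\wedge c(F,h)+\frac12\int_{\partial Y/B}e\wedge c(F,h),\tag{4.1}$$

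where $e$ denotes the respective vertical Euler forms.

Call the data *split* if every point has a neighbourhood $P\times C$ of the following kind:

- $P\to B$ is a submersion and $C$ is a fixed manifold, possibly a point;
- the geometry is a product;
- $(F,h)$ is pulled back from $P$, and $v$ is a vector field on $C$.

The data defining $\widehat{\operatorname{tr}}$ are split. An *inessential change* is a family of split data in which only the metric and vector field on $C$ vary.

**Lemma 4.1.** *Let $x=\operatorname{cycl}(F,h)$.*

*(a) For an inessential change, the integral of $\operatorname{curv}\hat t_v(x)$ over the parameter interval is zero. In particular $\hat t_v(x)$ does not change.*

*(b) For split data, the field $v\pm s\partial_s$ on $O\times\mathbb R$ gives $\pm\hat t_v(x)$.*

*Proof.* Let $p$ be the fibre dimension of $P$ and let $q=\dim C$. Restrict an orientation-twisted $O(p)\times O(q)$-equivariant form to $0\times\mathbb R^q$. Its coefficients are polynomials on $\mathfrak o(p)$ that transform by the determinant. They are therefore divisible by the Pfaffian, and vanish if $p$ is odd.

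So if the form has total degree $i$, its pullback by $v$ has degree at most $i-p$ in the directions of $C$ and the parameter. In (a) we have $i=p+q$, whereas a nonzero integral requires degree $q+1$ in those directions.

In (b), first use the product Thom form $U\wedge u_1$. Then $\Phi$ is replaced by $\Phi\times(\pm\mathrm{id})$, which gives the claim. By the equivariant Thom isomorphism, $u_{n+1}-u_n\wedge u_1=d\gamma$ for a compactly supported $O(n)$-equivariant form $\gamma$ of degree $n=p+q$.

By (3.1), changing the Thom form contributes the fibre integral of $c(F,h)$ times the pullback of $\gamma$. This integrand has degree at most $q$ along $C\times\mathbb R$, so its integral vanishes. ∎

Changing the length of a collar is inessential. So is changing the rounding of a product corner $P\times[0,1)^2$ within the second factor. We always round corners in this way.

**Proposition 4.2.** *The class $\widehat{\operatorname{tr}}(\operatorname{cycl}(F,h))$ satisfies (S) for product data, and (G) for data that are products near $Y_0$. If $Y=D(V)$ over a finite cover $p:\widetilde B\to B$, and $(F,h)$ is pulled back from $\widetilde B$, it equals $\operatorname{cycl}(p_*F,p_*h)$.*

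*Proof.* Property (S) follows from Lemma 4.1.

For (G), take a neck $Y_0\times[-3,3]$ and add $w(s)\partial_s$ to the vector field, where $w(s)=-s$ on $[-2,2]$ and $w=0$ near $\pm3$. This change is inessential. The set $\{|v|\le1\}$ now separates into three pieces. The outer pieces give the transfers of $Y_1$ and $Y_2$. By Lemma 4.1(b), the middle piece gives minus the transfer of $Y_0$.

For the disc bundle, $x$ is pulled back from $\widetilde B$. No deformation of the connection or of $v$ affects the transfer, since $v^*U$ has too small a degree to integrate over a disc fibre and an interval. So we may take $O=V$, with the pulled-back connection and $v(y)=y$.

Embed $V\subset V\oplus V^\perp=\widetilde B\times\mathbb R^k\subset B\times\mathbb R^k$. Then $\Phi$ followed by the projection to $\widetilde B\times\mathbb R^k$ is the identity. So the transfer of $D(V)$ equals that of $\widetilde B$.

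For sheaves of $E_\infty$-spaces, $p_*$ is also left adjoint to $p^*$, and the counit is summation over the sheets. The transfer of $\widetilde B$ is induced by a sheaf map $p_*p^*\widehat{\mathcal K}\to\widehat{\mathcal K}$. Its adjoint is the contribution of a single sheet, namely suspension followed by integration. This is the identity, so the transfer is the counit. The counit commutes with the sheaf map $\operatorname{cycl}$. ∎

## 5. Torsion forms

For fibres with boundary we use absolute boundary conditions. We need four facts.

**Transgression** [BL], [Zh, Theorem 2.19]. The form $d\mathcal T+\sum(-1)^ic(H^i,h_{L^2})$ equals the right side of (4.1).

**Gluing** [PZZ1, main theorem]. Let a bundle with closed fibres be a union $M_1\cup M_2$ with $M_1\cap M_2=P\times I$. Suppose that $P$ has closed fibres and that all data are products on $P\times I$. Then, for any flat complex bundle,

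$$\mathcal T(M_1\cup M_2)-\mathcal T(M_1)-\mathcal T(M_2)+\mathcal T(P\times I)+T_{\rm MV}$$

is exact. Here $T_{\rm MV}$ is the torsion form of the Mayer–Vietoris sequence with its $L^2$-metrics.

**Duality** [BL]. The form $\mathcal T$ vanishes for closed oriented even-dimensional fibres with trivial coefficients and constant $h$.

**Products** [BL, Proposition 3.28]. If at most one of $Y,Y'$ has boundary, then, modulo constants,

$$\mathcal T(Y\times_BY';F\boxtimes F')=\chi(Y';F')\,\mathcal T(Y;F)+\chi(Y;F)\,\mathcal T(Y';F').\tag{5.1}$$

The proof is the same with boundary. In the notation of [BL], the operators $D_t$ of the two factors anticommute, and the number operators $N$ add. The torsion integrand is obtained by applying $1+2\partial_s$ at $s=1$ to $\operatorname{Tr}_s[Ne^{sD_t^2}]$. This supertrace factors, and $\operatorname{Tr}_s[e^{sD_t^2}]$ is the Euler characteristic.

For connected $B$ define

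$$\tau(Y)=\mathcal T(Y)+\sum_i(-1)^i\lambda(H^i_{\mathbb C},h_{L^2})\in\overline\Omega(B).$$

Then

$$\operatorname{ind}(F,h)=\sum_i(-1)^i\mu(H^i)+a(\tau(Y))\pmod{a(\mathbb R)}.\tag{5.2}$$

Inessential changes do not alter $\tau$. To see this, work over $\mathbb R\times B$ with the pulled-back metrics $h_S$. Then $d\tau$ differs from (4.1) by a form pulled back from $B$. The claim follows from Lemma 4.1(a) and Stokes' theorem.

By Lemma 3.1, $T_{\rm MV}$ is the alternating sum of the torsion forms of its constituent short exact sequences. It is therefore the alternating sum of the values of $\lambda$ on its terms. So if $A$ and $A'$ have common boundary $P$, the gluing formula and (5.1) give

$$\tau(A\cup_PA')=\tau(A)+\tau(A')-\tau(P).\tag{5.3}$$

Writing $\mathcal DY$ for the fibrewise double, we obtain

$$2\tau(Y)=\tau(\mathcal DY)+\tau(\partial Y).\tag{5.4}$$

**Proposition 5.1.** *The invariant $\tau$ satisfies (S) and (G), for the same data as in Proposition 4.2.*

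*Proof.* We use Igusa's doubling argument [Ig]. All identifications below preserve the data up to inessential changes.

For (S), let $P=\partial Y$. Then

$$\mathcal D(Y\times I)=(Y\times S^1)\cup_{P\times S^1}(P\times D^2),\qquad \partial(Y\times I)=\mathcal DY.$$

Formulas (5.1), (5.3) and (5.4) give $2\tau(Y\times I)=\tau(P)+\tau(\mathcal DY)=2\tau(Y)$. We may divide by 2 in $\overline\Omega(B)$.

For (G), put $P=\partial Y_0$, $A_i=Y_i\cap\partial Y$ and $V_i=Y_i\cup_{A_i}Y_i$ for $i=1,2$. Then

$$\mathcal DY_i=V_i\cup_{\mathcal DY_0}(Y_0\times I),\qquad\partial Y_i=A_i\cup_PY_0.$$

Using (S), and then (5.4) for $Y_0$, we get

$$2\tau(Y_i)=\tau(V_i)+\tau(A_i)+2\tau(Y_0)-\tau(\mathcal DY_0)-\tau(P)=\tau(V_i)+\tau(A_i).$$

Finally, $\mathcal DY=V_1\cup_{\mathcal DY_0}V_2$ and $\partial Y=A_1\cup_PA_2$. Hence

$$2\tau(Y)=2\tau(Y_1)+2\tau(Y_2)-\tau(\mathcal DY_0)-\tau(P)=2\big(\tau(Y_1)+\tau(Y_2)-\tau(Y_0)\big).\qquad\blacksquare$$

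**Proposition 5.2.** *With trivial coefficients, $\tau(D(V))=J(V)$.*

*Proof.* This follows from the sphere bundle computations of [Bu, BGo]. We give the derivation to fix the normalization.

Since $c=0$, the invariant $\tau$ is independent of the geometry. For rotation-invariant geometry, $\tau(D(V))$ is the class of the closed form $\mathcal T$. It is thus a real characteristic class of $V$, and it is stable by (S). It suffices to compute it on sums of complex line bundles.

For complex $V$, duality and (5.4) give $2\tau(D(V))=\tau(S(V))$. Apply (5.1) and (5.3) to the decomposition

$$S(V\oplus V')=(S(V)\times_BD(V'))\cup(D(V)\times_BS(V')).$$

This shows that $\tau(S(V))$ is additive in complex $V$.

It remains to treat a circle bundle with fibres of length $2\pi$ and curvature $2\pi y$. On the $m$-th Fourier mode, $D_t^2=-\frac t4(m-2\pi iy/t)^2$. Poisson summation, followed by integration in $t$, shows that in positive degrees

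$$\mathcal T=\sum_{n\ne0}\frac1{2|n|}\Big(1-\frac y{2\pi in}\Big)^{-3/2}=\sum_{k\ge1}\frac{(4k+1)!}{2^{4k}((2k)!)^2}\,\frac{\zeta(2k+1)}{(2\pi i)^{2k}}\,y^{2k}.$$

The functional equation gives $\zeta(2k+1)/(2\pi i)^{2k}=2\zeta'(-2k)/(2k)!$. So the sum is $2J(V)$. ∎

## 6. Proof of Theorem A

For a bundle $Y$ with compact fibres and vertical tangent bundle $T$, put

$$\Delta(Y,F)=\operatorname{ind}(F,h)-\widehat{\operatorname{tr}}(\operatorname{cycl}(F,h))-a\big(\operatorname{tr}(\operatorname{rk}(F_{\mathbb C})J(T))\big).$$

By transgression and (4.1), this class is flat. By (3.1), it is independent of the geometry and of $h$. It is therefore a natural class in $\mathcal F_R^0(B)$.

On each component of $B$, subtract from $\Delta$ the pullback of its value at a point. Call the result $\delta$. We apply Theorem C with $E=\mathcal F_R$ and with $\mathcal X$ the classifying space of the groupoid of finitely generated $R$-modules. It suffices to check the axioms for $\Delta$ modulo $a(\mathbb R)$.

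The first term of (5.2) satisfies (S) and (G) by homotopy invariance and Mayer–Vietoris. The second does so by Proposition 5.1. The differential transfer does so by Proposition 4.2, and the correction does so because $J$ is stable.

For (N), let $Y=D(V)$ over a finite cover $p:\widetilde B\to B$. We may take $(F,h)$ to be pulled back from $\widetilde B$, and the discs to be rotation-invariant of volume 1. By (5.1) and Proposition 5.2,

$$\operatorname{ind}(F,h)=\operatorname{cycl}(p_*F,p_*h)+a\big(p_*(\operatorname{rk}(F_{\mathbb C})J(V))\big)\pmod{a(\mathbb R)}.$$

Proposition 4.2 now gives (N). Thus $\delta=0$.

It remains to show that $\Delta=0$ when $B$ is a point and $Y=Z$ is closed. Let $v$ be a Morse–Smale gradient field, and write $|p|$ for the index of a zero $p$. Put

$$x=\operatorname{cycl}(F,h),\qquad x_v=\sum_{v(p)=0}(-1)^{|p|}x|_p.$$

Integrating $(sv)^*U$ over $s\in[0,\infty)$ gives the Mathai–Quillen current $\Psi$, a functional on 1-forms. We fix its sign by

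$$\Psi(d\phi)=\int_Z\phi\,e-\sum_p(-1)^{|p|}\phi(p).$$

Let $\Psi_s$ be the corresponding integral over $[0,s]$, and let $c_1$ be the 1-form part of $c(F,h)$.

Near each zero write $x=x|_p+a(\phi)$ with $\phi(p)=0$. For large $s$, formula (3.1) and the locality of $\hat t_{sv}$ give

$$\widehat{\operatorname{tr}}(x)=x_v+a\Big(\Psi_s(c_1)+\int_Z\phi\,(sv)^*U\Big).$$

By Stokes' theorem, the number in parentheses is independent of large $s$. Its limit is $\Psi(c_1)$.

Let $T_v$ be the torsion of the Thom–Smale complex, with the metric from $h$ on cochains and the $L^2$-metric on cohomology. This complex is defined over $R$. Breaking it into short exact sequences and applying Lemma 3.2 gives

$$\operatorname{ind}(F,h)=x_v+a(\mathcal T-T_v).$$

The Bismut–Zhang theorem [BZ, Theorem 0.2] states that $\mathcal T-T_v=\Psi(c_1)$. Our sign agrees with theirs, since replacing $h$ by $e^{2\phi}h$ changes both sides by $\operatorname{rk}(F_{\mathbb C})\Psi(d\phi)$. Hence $\Delta=0$.

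Finally, Lott's pushforward is $\pi_!(F,h,\alpha)=(H,h_{L^2},\int_Ze\wedge\alpha-\mathcal T)$. The statement about $\kappa$ therefore follows from property 2 of the transfer. ∎

## 7. The order of the correction

**Proof of Theorem B(i).** We may assume that $M$ is connected and that $\dim Z>0$. Put $V=TZ\otimes\mathbb C$. Apply Theorem A to the bundle $S(V)\to M$, with the constant local system having the same stalk as $F$.

These spheres carry a nowhere-zero vertical vector field. So both the transfer and the correction vanish. The cohomology bundles are constant, with constant metrics. By the proof of Proposition 5.2, the analytic index is $a(2\operatorname{rk}(F_{\mathbb C})J(V))$ plus a constant class.

Restriction to a point shows that the constant is zero. Since $J(V)=2J(TZ)$, we get

$$4\,a\big(\operatorname{rk}(F_{\mathbb C})J(TZ)\big)=0\quad\text{in }\widehat{KR}(M).$$

Applying $\widehat{\operatorname{tr}}$ for $M\to B$ shows that the correction is killed by 4.

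The assertion about rank is understood with respect to the ranks available over $R$: the correction vanishes whenever the virtual rank of $F_{\mathbb C}$ is 4 times the complex rank of a virtual $R$-module. For a number ring, or whenever $m=1$, this is ordinary divisibility by 4. ∎

**Proof of Theorem B(ii).** Let $M=S(W\oplus\mathbb R)$, with round fibres. Let $x\in\pi_0\mathcal F_{\mathbb Z}$ be the class of $\mathbb Z$ with its standard metric.

By duality, $\mathcal T=0$. The cohomology bundles are constant, with constant metrics. So the analytic index is pulled back from a point, already in Lott's group.

The class $\operatorname{tr}(1)$ in the stable cohomotopy of $S^8$ is the fibrewise categorical dimension of $\mathbb S\vee S^W$. The dimension of invertible spectra is multiplication by $\eta$ on the Picard spectrum [BW]. Also, the J-homomorphism sends $W$ to $\sigma\in\pi_7\mathbb S$. Hence

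$$\operatorname{tr}(x)=2x+\eta\sigma\,x\in\pi_0\mathcal F_{\mathbb Z}\oplus\pi_8\mathcal F_{\mathbb Z}.$$

We show that $\eta\sigma\,x\ne0$ for *every* lift $x$ of $1\in K_0(\mathbb Z)$. This disproves Lott's conjecture for every natural map, independently of Theorem A.

Let $\Lambda=\mathbb Z/2^\infty$, and let $y\in\pi_9(\mathbb S;\Lambda)$ have Bockstein $\eta\sigma$. By Borel's theorem, $\pi_9\mathcal F_{\mathbb Z}=\ker(K_9(\mathbb Z)\to\mathbb R)$ is torsion. So the Bockstein $\pi_9(\mathcal F_{\mathbb Z};\Lambda)\to\pi_8\mathcal F_{\mathbb Z}$ is injective. It therefore suffices to show that $y$ has nonzero image in $K_9(\mathbb Z;\Lambda)$.

Complete $KO$ and $KU$ at 2, and let $\mathbf c:KO\to KU$ be complexification. Put

$$\mathbf J=\operatorname{fib}(\psi^3-1:KO\to KO),\qquad \mathbf{JK}=\operatorname{fib}(\mathbf c(\psi^3-1):KO\to KU).$$

The map $K\mathbb Z\to KO$ lifts to $\mathbf{JK}$; this is Bökstedt's map [Bö]. Indeed, under Suslin's equivalence $K\mathbb C^\wedge_2\simeq ku^\wedge_2$, the operation $\psi^3$ is induced by a field automorphism of $\mathbb C$, and this automorphism fixes $\mathbb Z$. Since $\pi_1KU=0$, the composite $\mathbb S\to K\mathbb Z\to\mathbf{JK}$ factors through the unit of $\mathbf J$.

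By Adams' computation, $\sigma$ maps to $\partial\beta\in\pi_7\mathbf J$ for a generator $\beta\in\pi_8KO$. So $\eta\sigma$ maps to $\partial(\eta\beta)$. Let $z$ be the generator of $\pi_{10}(KO;\Lambda)=\mathbb Z/2$. Its Bockstein is $\eta\beta$.

Since $\pi_9\mathbf J$ is finite, $y$ maps to $\partial z$ in $\pi_9(\mathbf J;\Lambda)$. It therefore maps to $\partial(\mathbf cz)$ in $\pi_9(\mathbf{JK};\Lambda)$.

Now $\mathbf cz\neq0$, by the cofibre sequence $\Sigma KO\xrightarrow{\eta}KO\xrightarrow{\mathbf c}KU$ and the vanishing of $\pi_9(KO;\Lambda)$. Moreover, $\psi^3-1$ is zero on $\pi_{10}(KO;\Lambda)=\mathbb Z/2$, so $\partial$ is injective on $\pi_{10}(KU;\Lambda)$. Hence $\eta\sigma\,x\ne0$.

The fibres $S^8$ and $\mathbb{RP}^8$ have Euler characteristics 2 and 1. In both cases the vertical tangent bundle has the real Pontryagin classes of $W$. So the two corrections are $2a(J(W))$ and $a(J(W))$. By Theorem A the first equals $\eta\sigma\,x$, which has order 2. The second therefore has order 4. ∎

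**Proof of Corollary D.** Take $R=k$ and $x=\operatorname{cycl}(F,h)$. Theorem A gives $a(\mathcal T)=\widehat{\operatorname{tr}}(x)$.

The involution $\iota=(-1)\oplus1$ of $T\oplus\nu$ fixes the image of $\Phi$, since $v=0$. It negates $U$, since $\dim Z$ is odd. So $\tilde x+\iota^*\tilde x$ is the suspension of a flat class $x'$, and $2\widehat{\operatorname{tr}}(x)=\operatorname{tr}(x')$.

The rational Euler class vanishes, so the transfer is a torsion stable map. Hence a nonzero multiple of $\mathcal T$ lies in $\ker a$, the regulator image of $Kk^{-1}(B)$. Evaluating on integral cycles gives the result. ∎

## References

[BG] U. Bunke, D. Gepner, *Differential function spectra, the differential Becker–Gottlieb transfer, and applications to differential algebraic K-theory*, arXiv:1306.0247.

[BGo] J.-M. Bismut, S. Goette, *Families torsion and Morse functions*, Astérisque 275 (2001).

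[BL] J.-M. Bismut, J. Lott, *Flat vector bundles, direct images and higher real analytic torsion*, J. Amer. Math. Soc. 8 (1995).

[BNV] U. Bunke, T. Nikolaus, M. Völkl, *Differential cohomology theories as sheaves of spectra*, J. Homotopy Relat. Struct. 11 (2016).

[Bö] M. Bökstedt, *The rational homotopy type of $\Omega\mathrm{Wh}^{\mathrm{Diff}}(*)$*, Lecture Notes in Math. 1051 (1984).

[BP] B. Botvinnik, N. Perlmutter, *Stable moduli spaces of high-dimensional handlebodies*, J. Topol. 10 (2017).

[BT] U. Bunke, G. Tamme, *Multiplicative differential algebraic K-theory and applications*, Ann. K-Theory 1 (2016).

[Bu] U. Bunke, *Equivariant higher analytic torsion and equivariant Euler characteristic*, Amer. J. Math. 122 (2000).

[BW] M. Bökstedt, F. Waldhausen, *The map $BSG\to A(*)\to QS^0$*, Ann. of Math. Stud. 113 (1987).

[BZ] J.-M. Bismut, W. Zhang, *An extension of a theorem by Cheeger and Müller*, Astérisque 205 (1992).

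[Do] A. Dold, *The fixed point transfer of fibre-preserving maps*, Math. Z. 148 (1976).

[DWW] W. Dwyer, M. Weiss, B. Williams, *A parametrized index theorem for the algebraic K-theory Euler class*, Acta Math. 190 (2003).

[Ge] J. Genauer, *Cobordism categories of manifolds with corners*, Trans. Amer. Math. Soc. 364 (2012).

[Go] S. Goette, *Morse theory and higher torsion invariants I, II*, arXiv:math/0111222, math/0305287.

[Ig] K. Igusa, *Axioms for higher torsion invariants of smooth bundles*, J. Topol. 1 (2008).

[LF] J. Lobo Fernandes, *Stable moduli spaces of odd-dimensional manifold triads*, arXiv:2510.17986.

[Lo] J. Lott, *Secondary analytic indices*, arXiv:dg-ga/9503005.

[Oh] C. Ohrt, *Axioms for higher twisted torsion invariants of smooth bundles*, arXiv:1211.4058.

[PY] M. Puchol, J. Yan, *Generalized Morse functions, excision and higher torsions*, arXiv:2407.17100.

[PZZ1] M. Puchol, Y. Zhang, J. Zhu, *Adiabatic limit, Witten deformation and analytic torsion forms*, arXiv:2009.13925.

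[PZZ2] M. Puchol, Y. Zhang, J. Zhu, *A comparison between the Bismut–Lott torsion and the Igusa–Klein torsion*, arXiv:2105.11985.

[RW] O. Randal-Williams, *'Group-completion', local coefficient systems and perfection*, Q. J. Math. 64 (2013).

[Wa] F. Waldhausen, *Algebraic K-theory of spaces, a manifold approach*, CMS Conf. Proc. 2 (1982).

[Zh] J. Zhu, *On the gluing formula of real analytic torsion forms*, Int. Math. Res. Not. (2015); arXiv:1405.3025.
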